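\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
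\newcommand{\bz}{\mathbf z}
\newcommand{\bW}{\mathbf W}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\gw}{\gamma_{\mathrm w}}
\newcommand{\sfb}{\mathsf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}\,#1\mspace{2mu}{:}}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\renewcommand\labelenumi{\rm(\roman{enumi})}

\begin{document}

\title[Non-unique ergodicity for the hyperbolic $P(\Phi)_2$-model]{The sharp uniqueness condition and non-unique ergodicity for the hyperbolic $P(\Phi)_2$-model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the invariant measures of the Markov process defined by $u_{tt}+u_t+(1-\Delta)u+\wick{p(u)}=\sqrt2\,\xi$ on $\T^2$, where $p$ is any polynomial of odd degree at least three with positive leading coefficient. Tolomeo proved that the Gibbs measure is the only invariant measure under which the nonlinearity has a finite first moment. We show that a logarithmic moment of the time-integrated norm of the nonlinearity is enough, and that no weaker moment is. In particular, unconditional uniqueness is false. There is a continuum of ergodic invariant measures, and the position marginals of the invariant measures are dense among all probability measures.

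The new measures are carried by ordinary global strong solutions. We obtain them by repeatedly replacing an external force with the resonant self-interaction of high frequency waves, which need to be renewed only at rare times.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the stochastic damped wave equation
\begin{equation}\label{SDNLW}\tag{SDNLW}
Lu+\wick{p(u)}=\sqrt2\,\xi,\qquad L:=\partial_t^2+\partial_t+1-\Delta,
\end{equation}
on $\T^2=(\R/2\pi\Z)^2$. Here $\xi$ is a space-time white noise, and $p=P'$ is a polynomial
\[
p(x)=ax^m+\dotsb,\qquad a>0,\quad m\ge3\text{ odd}.
\]
Let $\gamma$ be the centred Gaussian measure with covariance $(1-\Delta)^{-1}$, let $\gw$ be the law of spatial white noise, and set $\bg=\gamma\otimes\gw$. Equation \eqref{SDNLW} is the kinetic Langevin dynamics of the $P(\Phi)_2$ field. It preserves the Gibbs measure
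\[
d\rho(u,u_t)\propto\exp\Big(-\int_{\T^2}\wick{P(u)}\Big)\,d\bg(u,u_t),
\]
see \cite{GKOT}. One aim of stochastic quantisation is to characterise such a measure as the only equilibrium of the dynamics. For the parabolic $P(\Phi)_2$ equation, uniqueness was proved in \cite{TW}. For cubic wave equations that need no renormalisation, it was proved in \cite{T1,FT}.

We work with the Markov process of \cite{T}, which rests on the local theory of \cite{GKO,GKOT}. Fix any sufficiently small $\eps>0$. Write $\cH^s=H^s\times H^{s-1}$, and use boldface for pairs such as $\bu=(u,\partial_tu)$. Let $S(t)$ be the propagator of $L$, so that $\|S(t)\|_{\cH^s\to\cH^s}\les e^{-t/2}$. For $\bu_0\in\cH^{-\eps}$, the linear solution is
\begin{equation}\label{linear}
\bz(t)=S(t)\bu_0+\bpsi(t),\qquad \bpsi(t)=\int_0^tS(t-t')(0,\sqrt2\,\xi(t'))\,dt'.
\end{equation}
Let $\Gamma$ be the set of $\bu_0$ such that, almost surely, $\wick{z^j}\in L^2_{\rm loc}(\R_+;W^{-\eps,4m/j})$ for $1\le j\le m$. For $\bu_0\in\Gamma$, there is a unique maximal solution $\bu=\bz+\bv$ with $\bv$ continuous in $\cH^{1-\eps}$. The process is killed at blowup, and it is killed at once if $\bu_0\notin\Gamma$. We denote its semigroup by $P_t$. An \emph{invariant measure} is a Borel probability measure $\mu$ on $\cH^{-\eps}$ with $P_t^*\mu=\mu$ for all $t$. Thus $\mu(\Gamma)=1$, and the solution with initial law $\mu$ is global. We write $\E_\mu$ for expectations over this stationary solution.

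Tolomeo \cite[Theorem 1.1]{T} proved that $\rho$ is ergodic, and that it is the only invariant measure with
\begin{equation}\label{W1}
\int\|\wick{p(u)}\|_{H^{-\eps}}\,d\mu<\infty.
\end{equation}
Since then, Barashkov, Di Ges\`u and Laarne \cite{BDL} have proved exponential convergence in $L^2(\rho)$ for the $\Phi^4_2$ model, and Czernik \cite{Cz} has studied uniqueness for a mean-field variant. These works do not address invariant measures of \eqref{SDNLW} that are singular with respect to $\rho$. We determine how far \eqref{W1} can be relaxed. Set
\[
\cN_t:=\int_0^t\|\wick{p(u(t'))}\|_{H^{-\eps}}\,dt',
\]
so that \eqref{W1} reads $\E_\mu\cN_1<\infty$.

\begin{theorem}\label{thm:unique}
For an invariant measure $\mu$, the following are equivalent.
\begin{enumerate}
\item $\mu=\rho$.
\item $\E_\mu\log(1+\cN_1)<\infty$.
\item $\limsup_{t\to\infty}t^{-1}\log(1+\cN_t)<\infty$ almost surely along the stationary solution.
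\end{enumerate}
\end{theorem}

It is natural to expect that no condition is needed at all. Our main result disproves this for every $p$ as above, and shows that Theorem \ref{thm:unique} is optimal.

\begin{theorem}\label{thm:main}
Let $\phi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\phi(x)=o(x)$ as $x\to\infty$. Let $\cM_\phi$ be the set of invariant measures $\mu$ such that
\begin{gather}
\E_\mu\,\phi\big(\log(1+\cN_1)\big)<\infty,\qquad \int\phi\big(\|\wick{p(u)}\|_{H^{-\eps}}\big)\,d\mu<\infty,\label{mom1}\\
\int\|\wick{u^j}\|_{W^{-\eps,\infty}}^q\,d\mu<\infty\quad\text{for all }1\le j<m,\ q\in\N.\label{mom2}
\end{gather}
For every Borel probability measure $\nu$ on $H^{-\eps}$, the measure $\nu\otimes\gw$ is a weak limit of elements of $\cM_\phi$. Moreover, $\cM_\phi$ contains a continuum of ergodic measures.
\end{theorem}

For example, for $\alpha>0$, the condition $\E_\mu[\log(1+\cN_1)]^\alpha<\infty$ implies $\mu=\rho$ if and only if $\alpha\ge1$. The same is true of the fixed-time condition $\int\|\wick{p(u)}\|_{H^{-\eps}}^\alpha d\mu<\infty$. Hence \eqref{W1} cannot be weakened as a moment condition at a fixed time, and the time integral in Theorem \ref{thm:unique} is essential.

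\subsection{The role of the logarithm}
The uniqueness proof in \cite{T} uses \eqref{W1} to write a stationary solution as a Gaussian field plus an element of $\cH^{1-\eps}$. The second term is a Duhamel integral over the whole past. Because of the damping, this integral converges as soon as the nonlinearity grows subexponentially. Theorem \ref{thm:unique} follows quickly from this observation and the coupling estimate of \cite{T}.

The observation also suggests what another invariant measure should look like. A burst of the nonlinearity of size $e^{CT}$ is remembered for a time of order $T$. If such bursts occur about once every $T$ units of time, for arbitrarily large $T$, then the present state feels infinitely many of them, and the logarithmic moment just fails. The difficulty is to make the equation produce these bursts by itself.

\subsection{Replacing a force by waves}
We start from \eqref{SDNLW} with a smooth external force $f_0$, which has a different equilibrium. On a long time interval $[0,T]$, we construct an approximate linear wave $w$ of very high frequency such that
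\[
w,\ w^2,\ \dots,\ w^{m-1}\approx0,\qquad aw^m\approx-f_0
\]
in a space of negative regularity. Adding $w$ to the solution has almost the same effect as applying $f_0$. The wave must be switched on at the start of the interval and off at the end, and this requires a new force $f_1$. The new force has size $e^{CT}$, but it is active only for a fraction $O(1/T)$ of the time. We then replace $f_1$ in the same way, with a much larger $T$, and continue. In the limit, no force is left. A bounded time interval meets only finitely many of the forces $f_k$, and for this reason the limit is a solution of the usual kind.

The waves are deterministic, while the noise occasionally makes the solution so large that they cease to be a small perturbation. We therefore need control for all times. It comes from two sources. First, the semigroup is hyperbounded with respect to $\rho$, so the solution recovers from a force of size $M$ in a time of order $\log M$. Second, a small feedback shift of the noise, modelled on \cite[Lemma 3.9]{T}, lets the solution with waves shadow a solution without them for a far longer time. We alternate long shadowing phases with short recovery phases.

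Several of these ideas have precedents. Cancelling an error by interactions of higher frequencies is the principle of Christ's construction \cite{Ch} and of convex integration. We also use concentration in space and in time, as in \cite{BV} and \cite{CL}. Such methods have produced non-unique weak solutions of semilinear wave equations \cite{QZ} and non-unique stationary weak solutions of stochastic fluid equations \cite{HZZ}. The effect of rapid oscillations on Wick powers underlies the support theorems of \cite{TW,Ma}, and high frequency perturbations cause the instability of the Wick ordered wave equation found in \cite{OOT,He}. Our proof of hyperboundedness follows the optimal transport method that Lu \cite{Lu} and Li and Lu \cite{LL} developed for convex potentials. We only need to allow an integrable defect of convexity.

\subsection{Structure of the paper}
\begin{description}
\item[Section 2] We prove two results that involve no renormalisation: a dimension-free hyperboundedness estimate (2.1), and the construction of the waves (2.2).
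\item[Section 3] We turn to \eqref{SDNLW}. We discuss Wick powers and Gibbs measures with an external field (3.1), the equation with a bounded force (3.2), and its long time bounds (3.3). We then carry out one step of the iteration (3.4), and prove Theorem \ref{thm:main} (3.5) and Theorem \ref{thm:unique} (3.6).
\end{description}

\subsection{Further remarks}
\begin{remark}
In contrast with the convex integration results above, the initial value problem is well posed for the data that we construct. The solutions are global and pathwise unique. The limits that define the Wick powers of $u$ and of $z$ up to order $m$ exist in $W^{-\eps,\infty}$, locally uniformly in time. In particular, the convention adopted outside $\Gamma$ plays no role in the construction.
\end{remark}

\begin{remark}
There is no conflict with convergence results such as \cite{BDL}, which concern initial laws that are absolutely continuous with respect to $\rho$. Every ergodic invariant measure other than $\rho$ is singular with respect to $\rho$.
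\end{remark}

\section{Hyperboundedness and waves with a prescribed power}

\subsection{Hyperboundedness for kinetic Langevin dynamics}
We write $\Ent(\cdot\,|\,\cdot)$ for relative entropy and $W_2$ for the quadratic Wasserstein distance. Let $U\in C^\infty(\R^d)$ have bounded derivatives of every order $\ge2$, with $\liminf_{|x|\to\infty}U(x)/|x|^2>0$. Normalise $U$ so that $\nu=e^{-U}dx$ is a probability measure. Let $X_t=(x_t,v_t)$ be the stationary solution of
\[
dx=v\,dt,\qquad dv=-\nabla U(x)\,dt-v\,dt+\sqrt2\,dB,
\]
with law $\varpi=\nu\otimes N(0,I)$.

\begin{proposition}\label{prop:fd}
There is an absolute constant $T_*\in\N$ with the following property. Suppose that there are a function $\cK\ge0$ and a number $K_0\ge\int\cK\,d\nu$ such that
\begin{gather}
U(y)-U(x)-\nabla U(x)\cdot(y-x)\ge\tfrac14|x-y|^2-\cK(y),\label{H1}\\
\tfrac12W_2^2(\varrho,\nu)\le4\Ent(\varrho\,|\,\nu)+K_0\label{H2}
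\end{gather}
for all $x,y\in\R^d$ and all probability measures $\varrho$. Then, for all $F,G\ge0$,
\[
\E[F(X_0)G(X_{T_*})]\le e^{K_0}\|F\|_{L^{3/2}(\varpi)}\|G\|_{L^{3/2}(\varpi)}.
\]
\end{proposition}

\begin{proof}
Fix $T\ge1$. By approximation, we may assume that $F,G\in C_b^\infty$ are bounded away from zero. We normalise them so that $\E[F(X_0)G(X_T)]=1$.

\smallskip\noindent\emph{Step 1: entropy balance.}
Let $A=v\cdot\nabla_x-\nabla U\cdot\nabla_v$ and $O=\Delta_v-v\cdot\nabla_v$. Use the semigroup and its adjoint to solve
\[
\partial_tg=(O-A)g,\quad g_0=F,\qquad\qquad\partial_tk=-(O+A)k,\quad k_T=G.
\]
Since the drift has bounded derivatives, $g_t$ and $k_t$ are bounded in $C_b^\infty$ for $t\in[0,T]$. They are also bounded away from zero. This justifies the computations below. The measures $\mu_t=g_tk_t\varpi$ have mass one, and integration by parts gives
\[
\frac d{dt}\int\log g_t\,d\mu_t=-\int|\nabla_v\log g_t|^2d\mu_t,\qquad
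\frac d{dt}\int\log k_t\,d\mu_t=\int|\nabla_v\log k_t|^2d\mu_t.
\]
Set
\[
H(t)=\Ent(\mu_t\,|\,\varpi),\quad I(t)=\int\big(|\nabla_v\log g_t|^2+|\nabla_v\log k_t|^2\big)d\mu_t,\quad J=\int_0^TI,\quad \bar H=\max_{[0,T]}H.
\]
Then $|H'|\le I$, and $\int\log F\,d\mu_0+\int\log G\,d\mu_T=\frac12(H(0)+H(T)+J)$. The entropy inequality gives $\log\|F\|_{L^{3/2}}\ge\int\log F\,d\mu_0-\frac23H(0)$, and likewise for $G$. Hence
\[
\log\big(\|F\|_{L^{3/2}}\|G\|_{L^{3/2}}\big)\ge\tfrac12J-\tfrac16\big(H(0)+H(T)\big)\ge\tfrac12J-\tfrac13\bar H.
\]
It therefore suffices to show that, for $T$ larger than an absolute constant,
\begin{equation}\label{goal}
\bar H\le\tfrac32J+2K_0.
\end{equation}

\smallskip\noindent\emph{Step 2: the position marginal.}
With $b=\nabla_v\log k-\nabla_v\log g$, we have $\frac d{dt}\int\ph\,d\mu_t=\int(A\ph+b\cdot\nabla_v\ph)\,d\mu_t$ for test functions $\ph$. Let $\varrho_t$ be the Lebesgue density of the $x$-marginal of $\mu_t$. Conditionally on $x$, let $\bar v$ and $\bar b$ be the means of $v$ and $b$, and let $\Sigma$ be the covariance of $v$. Taking moments in $v$ yields
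\[
\partial_t\varrho+\nabla\cdot(\varrho\bar v)=0,\qquad
\mathsf a:=\partial_t\bar v+\bar v\cdot\nabla\bar v=-\nabla U+\bar b-\varrho^{-1}\nabla\cdot(\varrho\Sigma).
\]
The fields $\bar v,\nabla\bar v,\Sigma$ are bounded, and $\mathsf a$ is continuous with at most linear growth. Split $H=H_x+H_v$, where $H_x=\Ent(\varrho\,|\,\nu)$. Gaussians minimise the relative entropy for given mean and covariance. Together with the Gaussian logarithmic Sobolev inequality, this gives
\begin{equation}\label{Hv}
\int\big(|\bar v|^2+\tr\Sigma-d-\log\det\Sigma\big)\varrho\le2H_v\le\int|\nabla_v\log(gk)|^2d\mu=2I-\int|b|^2d\mu.
\end{equation}

\smallskip\noindent\emph{Step 3: acceleration of the Wasserstein distance.}
Let $D(t)=\frac12W_2^2(\varrho_t,\nu)$. Fix $t$, and let $\nabla\psi$ be the Brenier map from $\varrho_t$ to $\nu$. Let $Y_s$ be the flow of $\bar v$ with $Y_t(x)=x$. Then $D(s)\le\frac12\int|Y_s-\nabla\psi|^2\varrho_t$, with equality at $s=t$. So the upper second symmetric derivative $D''$ satisfies
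\[
D''(t)\le\int\big(|\bar v|^2+(x-\nabla\psi)\cdot\mathsf a\big)\varrho.
\]
The distributional Hessian of the convex function $\psi$ dominates its Alexandrov Hessian $\nabla^2\psi$. We integrate by parts with a cutoff, which can be removed because $\nabla\psi\in L^2(\varrho)$. Using $\tr(\Sigma\nabla^2\psi)\ge d+\log\det\Sigma+\log\det\nabla^2\psi$, we get
\begin{align*}
-\int(x-\nabla\psi)\cdot\nabla\cdot(\varrho\Sigma)&\le\int\tr\big(\Sigma-\Sigma\nabla^2\psi\big)\varrho\\
&\le\int\big(\tr\Sigma-d-\log\det\Sigma-\log\det\nabla^2\psi\big)\varrho.
\end{align*}
The equation $\varrho=e^{-U(\nabla\psi)}\det\nabla^2\psi$ holds almost everywhere \cite[Theorem 4.8]{Vi}, so
\[
-\int\varrho\log\det\nabla^2\psi=-H_x+\int\big(U(x)-U(\nabla\psi)\big)\varrho.
\]
Now apply \eqref{H1} with $y=\nabla\psi(x)$, which has law $\nu$. Use also $(x-\nabla\psi)\cdot\bar b\le\frac14|x-\nabla\psi|^2+|\bar b|^2$ and \eqref{Hv}. The result is
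\[
D''\le2H_v-H_x+K_0+\int|b|^2d\mu\le3I-H+K_0.
\]
Both $D$ and the right-hand side are continuous, so this inequality also holds in the sense of distributions.

Test it against $\zeta\in C_c^\infty((0,T))$ with $\int\zeta=1$, $0\le\zeta\le C/T$ and $\int|\zeta''|\le C/T^2$. Since $H\ge\bar H-J$, and $D\le4\bar H+K_0$ by \eqref{H2}, we obtain
\[
\bar H-J\le3CT^{-1}J+K_0+CT^{-2}(4\bar H+K_0).
\]
For large $T$, this gives \eqref{goal}.
\end{proof}

\subsection{Waves with a prescribed power}
For the rest of the paper, we fix
\[
\kappa=\min(\eps/4,m^{-2}),\qquad\sigma=\kappa/4.
\]
Let $e_n(x)=e^{in\cdot x}$. For dyadic $N$, let $\pi_N$ be the projection onto the frequencies $|n|_\infty\le N$, and let $\pi_\infty$ be the identity. For $b=\sum\hat b(n)e_n$, set $\|b\|_{\cA^s}=\sum(1+|n|)^s|\hat b(n)|$. Then $\pi_N$ is a contraction on $\cA^s$, and
\begin{equation}\label{peetre}
\|bb'\|_{\cA^s}\le\|b\|_{\cA^{|s|}}\|b'\|_{\cA^s}.
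\end{equation}

\begin{proposition}\label{prop:wave}
There is $C=C(m,\sigma)$ with the following property. Let $T\ge1$, $\Lambda\ge e^T$, and let $F\in C_c^\infty((0,T)\times\T^2)$ be real with $\|F\|_{C^7}\le\Lambda$. Then there is a smooth real function $w$ on $[0,T]\times\T^2$, with $\|w\|_{C^1}\le\Lambda^C$, such that
\begin{gather*}
\|w^m-F\|_{\cA^{-\sigma}}+\|Lw\|_{\cA^{-\sigma}}+\|\partial_tw\|_{\cA^{-1-\sigma}}\le\Lambda^{-1},\\
\|(\pi_Nw)^j\|_{\cA^{-\sigma}}\le\Lambda^{-1}\quad(1\le j<m),\qquad\|(\pi_Nw)^m\|_{\cA^{-\sigma}}\le\|F\|_{\cA^{-\sigma}}+\Lambda^{-1}
\end{gather*}
at each time $t\in[0,T]$ and for all $N\le\infty$.
\end{proposition}

\begin{proof}
We use parameters $\Lambda\ll J\ll\delta^{-1}\ll M\ll K$, with $J,M\in\N$ and $K\in3\cdot2^{\N}$. Each is comparable to a large fixed power of the preceding one. In a bound such as $\delta^{-C}M^{-\sigma}$, the exponent $C$ does not depend on the choice of the later parameter $M$. Thus each error below can be made smaller than any fixed negative power of $\Lambda$. Write $s=x_1-t$.

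\smallskip\noindent\emph{Step 1: the ansatz.}
Expand $e^{mt/2}F(t,y_1+t,y_2)$ in a sine series in $t$. Two integrations by parts and the embedding $C^5\subset\cA^3$ give
\[
F(t,x)=e^{-mt/2}\sum_{l\ge1}B_l(s,x_2)\sin(\pi lt/T),\qquad\|B_l\|_{\cA^3}\le\Lambda^Cl^{-2}.
\]
The terms with $l>J$ contribute at most $\Lambda^C/J$ in $\cA^0$.

Fix $0\le\Theta\in C_c^\infty((0,1))$ with $\int\Theta^m=2\pi$. For $l\le J$, let $\Theta_l$ be the $2\pi$-periodisation of $\delta^{-1/m}\Theta(\cdot/\delta-l)$, and set $\theta_l(s)=\Theta_l(Ms)$. These functions have disjoint supports. The mean of $\theta_l^j$ is $1$ for $j=m$ and $O(\delta^{1/m})$ for $1\le j<m$. All its other frequencies are at least $M$. Hence
\begin{equation}\label{slab}
\|\theta_l^m-1\|_{\cA^{-\sigma}}+\max_{1\le j<m}\|\theta_l^j\|_{\cA^{-\sigma}}\les\delta^{1/m}+\delta^{-C}M^{-\sigma}.
\end{equation}
Set
\[
\tau_l=\frac{\pi l}{(m-1)T},\qquad q_l=\big\lceil\sqrt{2K\tau_l}\,\big\rceil,\qquad\omega_l=\sqrt{K^2+q_l^2}-K.
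\]
Then $M^{-C}K^{1/2}\le q_l\le M^CK^{1/2}\le K$ and $|\omega_l-\tau_l|\le M^CK^{-1/2}$. We define $w=w^{(1)}+w^{(2)}$ by
\begin{align*}
w^{(1)}&=e^{-t/2}\sum_{l\le J}\theta_l(s)\cos(Ks-\omega_lt)\cos(q_lx_2),\\
w^{(2)}&=c_*^{-1}e^{-t/2}\sum_{l\le J}\theta_l(s)B_l(s,x_2)\sin((m-1)Ks),
\end{align*}
where $c_*=m2^{1-m}\frac1{2\pi}\int_0^{2\pi}\cos^{m-1}y\,dy>0$.

\smallskip\noindent\emph{Step 2: the powers of $w$.}
For real $\alpha,\beta$, we have the resonance identity
\begin{equation}\label{res}
\frac1{4\pi^2}\iint_{[0,2\pi]^2}\big[\cos(\vartheta-\alpha)\cos y+\beta\sin((m-1)\vartheta)\big]^m\,d\vartheta\,dy=c_*\beta\sin((m-1)\alpha).
\end{equation}
To see this, consider the term of the binomial expansion with $i$ factors of the first kind. If $i$ is odd, its average in $y$ vanishes. If $i$ is even, the odd power $\sin^{m-i}((m-1)\vartheta)$ only has frequencies of size at least $m-1$. So the average in $\vartheta$ vanishes unless $i=m-1$. In that case, the top harmonic $2^{2-m}\cos((m-1)(\vartheta-\alpha))$ of $\cos^{m-1}(\vartheta-\alpha)$ gives \eqref{res}.

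Different values of $l$ do not interact in $w^j$. Expand the $l$-th term in the harmonics $e^{i(n_1Ks+n_2q_lx_2)}$. The coefficients are bounded by $M^C$ in $\cA^3$. By \eqref{peetre}, the terms with $(n_1,n_2)\ne0$ contribute at most $M^CK^{-\sigma/2}$ in $\cA^{-\sigma}$.

For $j<m$, the zero harmonic is $\theta_l^j$ times a function bounded by $\Lambda^C$ in $\cA^3$. After summing over $l\le J$, it is negligible by \eqref{slab}. For $j=m$, by \eqref{res}, the zero harmonics add up to
\[
e^{-mt/2}\sum_{l\le J}\theta_l^m(s)B_l(s,x_2)\sin((m-1)\omega_lt).
\]
By \eqref{slab} and the bound on $\omega_l-\tau_l$, this is $F$ up to a negligible error. We have proved the bounds on $w^j$ and on $w^m-F$. The same computation with $B_l=0$ shows that $(w^{(1)})^j$ is negligible for all $1\le j\le m$.

\smallskip\noindent\emph{Step 3: the linear equation.}
We have $L(e^{-t/2}b)=e^{-t/2}(\Box+\frac34)b$, where $\Box=\partial_t^2-\Delta$. Since $(K+\omega_l)^2=K^2+q_l^2$,
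\begin{align*}
\Box\big[\theta_l(s)e^{i(Ks-\omega_lt\pm q_lx_2)}\big]&=2i\omega_l\theta_l'(s)e^{i(Ks-\omega_lt\pm q_lx_2)},\\
\Box\big[\theta_l(s)B_l(s,x_2)e^{i(m-1)Ks}\big]&=-\theta_l(s)\,\partial_2^2B_l(s,x_2)\,e^{i(m-1)Ks}.
\end{align*}
The amplitudes on the right are bounded by $M^C$ in $\cA^1$, so $\|Lw\|_{\cA^{-\sigma}}\le M^CK^{-\sigma}$. A time derivative costs at most a factor $M^CK$. Therefore $\|\partial_tw\|_{\cA^{-1-\sigma}}\le M^CK^{-\sigma}$ by \eqref{peetre}, and $\|w\|_{C^1}\le M^CK$.

\smallskip\noindent\emph{Step 4: the projections.}
The functions $w^{(1)}$ and $w^{(2)}$ are sums of $O(J)$ terms $be_n$ with $\|b\|_{\cA^1}\le M^C$, where $|n|_\infty=K$ and $|n|_\infty=(m-1)K$ respectively. Because $K\in3\cdot2^\N$, each dyadic $N$ is at distance at least $K/3$ from both numbers. So $\pi_Nw$ differs from one of $0$, $w^{(1)}$, $w$ by at most $M^C/K$ in the algebra $\cA^0$. All these functions have norm at most $M^C$ in $\cA^0$. The bounds on $(\pi_Nw)^j$ now follow from Step 2.
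\end{proof}

\section{The hyperbolic $P(\Phi)_2$-model}

\subsection{Wick powers and Gibbs measures with an external field}
Let $\cC^s$ be the closure of $C^\infty(\T^2)$ in $B^s_{\infty,\infty}$. Multiplication is bounded from $\cC^{-\kappa}\times\cC^{1/5}$ to $\cC^{-\kappa}$. The norm of $\pi_N$ on $L^\infty$ is $O(\log^2(2N))$, so for $\delta>0$,
\begin{equation}\label{proj}
\|(1-\pi_N)b\|_{\cC^{s-\delta}}\les N^{-\delta/2}\|b\|_{\cC^s}.
\end{equation}
Let $\cI f$ be the solution of $Lv=f$ with zero initial data. Then
\begin{equation}\label{duhamel}
\|\cI f(t)\|_{\cC^{s+1/2}}+\|(\cI f,\partial_t\cI f)(t)\|_{\cH^{s+1-\kappa}}\les\int_0^te^{-(t-t')/4}\|f(t')\|_{\cC^s}\,dt'.
\end{equation}
The Sobolev bound follows from the bound on $S(t)$. For the H\"older bound, recall that the fundamental solution of $L$ is the periodisation of $e^{-t/2}k_t$, where
\[
k_t(x)=\frac{\cos\big(\frac{\sqrt3}2\sqrt{t^2-|x|^2}\big)}{2\pi\sqrt{t^2-|x|^2}}\mathbf 1_{\{|x|<t\}}.
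\]
This kernel satisfies $\|k_t\|_{L^1}\le t$ and $\|k_t(\cdot+y)-k_t\|_{L^1}\les(1+t)^2|y|^{1/2}$ for $|y|\le1$.

We need to multiply Wick powers by waves that are small only in $\cA^{-\sigma}$. For this purpose, let $\cX$ be the completion of $C^\infty(\T^2)$ under the norm
\[
\|Y\|_\cX=\sup_{n\in\Z^2}(1+|n|)^\sigma\|e_nY\|_{\cC^{-\kappa}}.
\]
This is finite for smooth $Y$, since $\sigma\le\kappa$. Directly from the definition,
\begin{equation}\label{prod}
\|bY\|_{\cC^{-\kappa}}\le\|b\|_{\cA^{-\sigma}}\|Y\|_\cX,\qquad\|vY\|_\cX\les\|v\|_{\cC^{1/5}}\|Y\|_\cX.
\end{equation}
Both $\cX$ and $\cA^{-\sigma}$ embed in $\cC^{-\kappa}\subset W^{-\eps,\infty}$.

Let $H_j(\cdot\,;c)$ be the Hermite polynomials with variance $c$, and let $c_N$ be the variance of $\pi_Nu(x)$ under $\gamma$. As in \cite{T}, we set
\[
\wick{u^j}=\lim_{N\to\infty}H_j(\pi_Nu;c_N)\qquad(N\text{ dyadic})
\]
whenever the limit exists. Suppose that the limits $\wick{z^j}$, $j\le m$, exist in $\cX$, and that $v\in\cC^{1/4}$. By \eqref{proj} and \eqref{prod}, they also exist for $z+v$, and
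\begin{equation}\label{binom}
\wick{(z+v)^j}=\sum_{i=0}^j\binom ji\wick{z^i}\,v^{j-i}.
\end{equation}
The same holds with $\cC^{-\kappa}$ in place of $\cX$, and for continuous functions of time. We write
\[
R(u)=1+\sum_{j=1}^m\|\wick{u^j}\|_\cX.
\]

\begin{lemma}\label{lem:gauss}
Let $\bz$ be the stationary process given by \eqref{linear} with $\bu_0\sim\bg$. For $j\le m$ and $T\ge1$, the sequence $H_j(\pi_Nz;c_N)$ converges almost surely in $C([0,T];\cX)$. For $q\ge2$,
\[
\big\|\sup_N\|H_j(\pi_Nz;c_N)\|_{C([0,T];\cX)}\big\|_{L^q(\Omega)}\le C_Tq^{j/2}.
\]
\end{lemma}

\begin{proof}
Let $\delta=\kappa/6$, and let $Y_N$ be the difference between the approximations at levels $N$ and $N/2$, the latter being zero for the first $N$. Let $Y$ denote either $Y_N(t)$ or $|t-t'|^{-\delta/2}(Y_N(t)-Y_N(t'))$. We have $\E|\hat z(t,n)|^2\les\jb n^{-2}$ and $\E|\partial_t\hat z(t,n)|^2\les1$. As in \cite{GKO}, Wick's theorem shows that the Fourier coefficients of $Y$ are uncorrelated and that
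\[
\E|\hat Y(n)|^2\les N^{-\delta}\sum_{n_1+\dots+n_j=n}\frac{\max_i\jb{n_i}^{2\delta}}{\jb{n_1}^2\dotsm\jb{n_j}^2}\les N^{-\delta}\jb n^{-2+3\delta}.
\]
So the Littlewood--Paley blocks $\Delta_l$ satisfy
\[
\E|\Delta_l(e_nY)(x)|^2\les N^{-\delta}\sum_{|n'|\les2^l}\jb{n'-n}^{-2+3\delta}\les N^{-\delta}2^{3\delta l}\min\Big(1,\frac{2^l}{\jb n}\Big)\le N^{-\delta}2^{3\kappa l/2}\jb n^{-\kappa}.
\]
By Gaussian hypercontractivity and Bernstein's inequality,
\[
\big\|\jb n^\sigma2^{-\kappa l}\|\Delta_l(e_nY)\|_{L^\infty}\big\|_{L^q(\Omega)}\les q^{j/2}N^{-\delta/2}2^{(2/q-\kappa/4)l}\jb n^{-\kappa/4}.
\]
For large $q$, we sum the $q$-th powers over $l$ and $n$ and get $\|Y\|_{L^q(\Omega;\cX)}\les q^{j/2}N^{-\delta/2}$. We conclude by Kolmogorov's criterion and a sum over $N$.
\end{proof}

We will also use Nelson's estimate; see \cite[Theorem V.7]{Si} and \cite[Section 8.6]{GJ}. Let $V=\sum_{j\le m+1}\int b_jH_j(\pi_Nu;c_N)\,dx$, where $b_{m+1}$ is a fixed positive constant and the other $b_j$ lie in a bounded subset of $L^\infty(\T^2)$. Then, for every $q<\infty$, the norm $\|e^{-V}\|_{L^q(\gamma)}$ is bounded uniformly in the $b_j$ and in $N\le\infty$.

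For $f\in C^\infty(\T^2)$, let $\rho_f=\nu_f\otimes\gw$ be the probability measure proportional to $e^{\jb{f,u}}\rho$. The next lemma reduces the density statement of Theorem \ref{thm:main} to the approximation of these measures.

\begin{lemma}\label{lem:dense}
For each $y_0\in C^\infty(\T^2)$, the Dirac mass at $y_0$ is a weak limit on $H^{-\eps}$ of measures $\nu_f$.
\end{lemma}

\begin{proof}
Given a smooth $w$, take $f=(1-\Delta)w+p(w)$. By the Cameron--Martin formula, the law of $y=u-w$ under $\nu_f$ is proportional to $e^{-V}\gamma$, where
\[
V(y)=\sum_{j=2}^{m+1}\int b_j\,\wick{y^j}\,dx,\qquad b_j=P^{(j)}(w)/j!.
\]
We have $\|\int b\,\wick{y^j}\|_{L^2(\gamma)}\les\|b\|_{H^{-1/2}}$. Together with Nelson's estimate, this shows that the normalised measures $e^{-V}\gamma$ converge in total variation whenever $b_2,\dots,b_m$ converge weakly-$*$ in $L^\infty$.

Take $w=y_0+\Theta(Kx_1)$, where $\Theta$ is smooth, periodic and odd. Let $\overline{\Theta^i}$ denote the mean of $\Theta^i$. As $K\to\infty$, we have $w\to y_0$ in $H^{-\eps}$, and
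\[
b_j\rightharpoonup\sum_{i=0}^{m+1-j}\frac{\overline{\Theta^i}}{i!\,j!}P^{(i+j)}(y_0).
\]
The largest exponent that occurs is the even number $i=m-1$, and it occurs only for $j=2$. By concentrating $\Theta$, we can keep $\overline{\Theta^{m-1}}$ equal to any positive number while $\overline{\Theta^i}\to0$ for $1\le i<m-1$.

Let $V_0$ be the potential $V$ for $w=y_0$. For $M>0$, let $\gamma_M\propto\exp(-\frac M2\int\wick{y^2})\gamma$ be the Gaussian measure with covariance $(1+M-\Delta)^{-1}$, and let $\nu^M\propto e^{-V_0}\gamma_M$. We have shown that the translate of $\nu^M$ by $y_0$ lies in the closure of $\{\nu_f\}$. It remains to prove that $\nu^M$ concentrates at $0$ as $M\to\infty$.

Under $\gamma_M$, the mean of $\wick{y^j}$ is $H_j(0;c)$ with $c=O(\log M)$. So $\int e^{-V_0}d\gamma_M\ge e^{-o(M)}$ by Jensen's inequality. Next,
\[
\Big\|\frac{d\gamma_M}{d\gamma}\Big\|_{L^2(\gamma)}^2=\prod_{n\in\Z^2}\Big(1-\frac{M^2}{(M+\jb n^2)^2}\Big)^{-1/2}\le e^{CM}.
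\]
Hence $\int e^{-2V_0}d\gamma_M\le(\int e^{-2qV_0}d\gamma_M)^{1/q}\le C_qe^{CM/q}$ for every $q\ge1$, so this integral is at most $e^{o(M)}$. Finally, for fixed $\eta>0$ and large $M$, Gaussian concentration gives $\gamma_M(\|y\|_{H^{-\eps}}>\eta)\le e^{-\eta^2M/8}$. By Cauchy--Schwarz,
\[
\nu^M(\|y\|_{H^{-\eps}}>\eta)\le e^{o(M)-\eta^2M/16}\to0.\qedhere
\]
\end{proof}

\subsection{Local and global theory with a bounded force}

\begin{definition}
Consider a filtered probability space carrying a white noise $\xi$. A \emph{force} is a progressively measurable $C(\T^2)$-valued process $f$, bounded uniformly in $(t,x,\omega)$. A \emph{solution with force $f$} is a process $u=z+v$ such that:
\begin{enumerate}
\item $\bz$ is given by \eqref{linear}, where $\bu_0$ is $\mathcal F_0$-measurable and $\Law(\bu_0)\ll\rho$;
\item $v\in C(\R_+;\cC^{1/4})$ and $v=\cI(f-\wick{p(z+v)})$.
\end{enumerate}
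\end{definition}

Since $\rho$ and $\bg$ are equivalent, Lemma \ref{lem:gauss} and \eqref{binom} show that $R(u(t))$ is finite and continuous in $t$. The map $v\mapsto\wick{p(z+v)}$ is Lipschitz from bounded subsets of $\cC^{1/4}$ to $\cC^{-\kappa}$. So \eqref{duhamel} gives local existence and pathwise uniqueness. It also shows that $\bv$ is continuous in $\cH^{1-\eps}$. For $f=0$, we therefore recover the Markov process of the introduction.

Let $P_N$ be obtained from $P$ by replacing each $x^j$ with $H_j(x;c_N)$, and let $p_N=P_N'$. For $f\in C^\infty(\T^2)$, the truncated equation
\begin{equation}\label{trunc}
Lu_N+\pi_Np_N(\pi_Nu_N)=f+\sqrt2\,\xi
\end{equation}
splits into a finite-dimensional Langevin equation and a linear equation. It is globally well posed and preserves $\rho_{f,N}\propto\exp(\jb{f,u}-\int P_N(\pi_Nu))\bg$. Apart from ergodicity, which comes from \cite{T}, the next result is the argument of \cite{Bo,GKOT}. We recall it in the form that we need.

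\begin{proposition}\label{prop:gwp}
For every force and every initial law $\ll\rho$, the solution is global, and $\Law(\bu(t))\ll\rho$ for all $t$. For $f\in C^\infty(\T^2)$, the measure $\rho_f$ is invariant and ergodic for the equation with force $f$. The corresponding stationary solution is the limit in law, in $C(\R_+;\cH^{-\eps})$, of the stationary solutions of \eqref{trunc}.
\end{proposition}

\begin{proof}
First let $f\in C^\infty(\T^2)$, and write $u_N=z+v_N$. By Nelson's estimate, $d\rho_{f,N}/d\bg\to d\rho_f/d\bg$ in $L^2(\bg)$. By \eqref{proj} and \eqref{duhamel},
\[
\|v_N\|_{C([0,T];\cC^{1/4})}\les1+\int_0^T\|p_N(\pi_Nu_N)\|_{\cC^{-\kappa}}\,dt.
\]
When $\bu_0\sim\rho_{f,N}$, the right-hand side has bounded expectation, by invariance and Lemma \ref{lem:gauss}. Hence $v_N$ is bounded in probability when $\bu_0\sim\rho_f$. Almost surely, $\pi_Np_N(\pi_N(z+v))\to\wick{p(z+v)}$ in $\cC^{-1/4}$, uniformly for $t\le T$ and for $v$ in bounded subsets of $\cC^{1/4}$. By Gronwall's inequality, $v_N$ is Cauchy in probability. Its limit solves the equation on $[0,T]$, and invariance passes to the limit.

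Now let $f$ be any force, with $|f|\le M$. By Girsanov's theorem, there is a probability $\mathbb Q$, equivalent to $\PP$ on $\mathcal F_T$ and equal to it on $\mathcal F_0$, under which $\xi+f/\sqrt2$ is a white noise on $[0,T]$. Under $\mathbb Q$ the equation has no force. This gives global existence and absolute continuity. For later use, we note that Cauchy--Schwarz gives
\begin{equation}\label{girsanov}
\E Y\le e^{CM^2T}(\E_{\mathbb Q}Y^2)^{1/2}\qquad\text{for $\mathcal F_T$-measurable }Y\ge0.
\end{equation}
For $f\in C^\infty(\T^2)$, the transition probabilities with and without the force are equivalent for $\rho$-almost every starting point. The two equations thus have the same invariant sets up to null sets. So $\rho_f$ is ergodic because $\rho$ is.
\end{proof}

\subsection{Long time bounds}

\begin{proposition}\label{prop:hyper}
The operator $P_{T_*}$ is bounded from $L^{3/2}(\rho)$ to $L^3(\rho)$.
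\end{proposition}

\begin{proof}
Give the range of $\pi_N$ the $L^2$ inner product. For $f=0$, the low modes of \eqref{trunc} follow the Langevin dynamics of
\[
U(x)=\tfrac12\|x\|_{H^1}^2+\int_{\T^2}P_N(x)+\text{const}.
\]
Let $\nu=e^{-U}dx$. We check \eqref{H1} and \eqref{H2} with $K_0$ independent of $N$.

With $\theta=x-y$, the left-hand side of \eqref{H1} equals
\[
\frac12\|\theta\|_{H^1}^2+\frac{ma}{m+1}\int\theta^{m+1}+\sum_{j=2}^m\frac{j-1}{j!}\int P_N^{(j)}(y)\,\theta^j.
\]
Let $E=1+\|\theta\|_{H^1}^2+\int\theta^{m+1}$. For $j\le m$, we have $\|\theta^j\|_{L^1}\les E^{m/(m+1)}$ and $\|\theta^j\|_{W^{1,1}}\les E^{m/2}$. By interpolation, $\|\theta^j\|_{B^\kappa_{1,1}}\les E^\alpha$, where $\alpha=(1-\kappa)\frac m{m+1}+\kappa\frac m2<1$. Duality and Young's inequality give \eqref{H1} with
\[
\cK(y)=C\Big(1+\max_{2\le j\le m}\|P_N^{(j)}(y)\|_{\cC^{-\kappa}}\Big)^{1/(1-\alpha)}.
\]
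Let $\gamma^N$ be the image of $\gamma$ under $\pi_N$. By Nelson's estimate, $Z=\|d\nu/d\gamma^N\|_{L^2(\gamma^N)}^2$ is bounded in $N$. So $\int\cK\,d\nu$ is bounded, by Lemma \ref{lem:gauss}. The entropy inequality gives $\Ent(\varrho\,|\,\gamma^N)\le2\Ent(\varrho\,|\,\nu)+\log Z$. By Talagrand's Gaussian inequality $W_2^2(\cdot,\gamma^N)\le2\Ent(\cdot\,|\,\gamma^N)$,
\[
\tfrac12W_2^2(\varrho,\nu)\le W_2^2(\varrho,\gamma^N)+W_2^2(\nu,\gamma^N)\le4\Ent(\varrho\,|\,\nu)+4\log Z.
\]
This is \eqref{H2}.

The derivatives of $U$ are unbounded, so we approximate once more, with $N$ fixed. Take $\chi\in C_c^\infty(\R;[0,1])$ equal to $1$ near $0$. Replace $P_N$ by the function that agrees with it near $0$ and has second derivative $\chi(\cdot/\lambda)P_N''$. These functions are bounded below uniformly for large $\lambda$. Call the resulting potential and measure $U_\lambda$ and $\nu^\lambda$.

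The negative part of $P_N''$ is integrable. Hence the left-hand side of \eqref{H1} for $U_\lambda$ is at least $\frac12|x-y|^2-C_N|x-y|$. The smallest admissible defect $\cK_\lambda(y)$ is therefore bounded uniformly in $\lambda$ and $y$. It depends only on $U_\lambda$ in a ball of fixed radius about $y$, so $\cK_\lambda(y)\le\cK(y)$ once $\lambda$ is large, depending on $y$. By dominated convergence, $\limsup_\lambda\int\cK_\lambda\,d\nu^\lambda\le\int\cK\,d\nu$, and the constants $Z$ converge as well. Thus Proposition \ref{prop:fd} applies to $U_\lambda$ for large $\lambda$, with $K_0$ independent of $N$.

Let $\lambda\to\infty$, using that the two diffusions agree until they leave a large ball. Then let $N\to\infty$, using Proposition \ref{prop:gwp}. We obtain
\[
\int F\,P_{T_*}G\,d\rho\le e^{K_0}\|F\|_{L^{3/2}(\rho)}\|G\|_{L^{3/2}(\rho)}
\]
for bounded continuous $F,G\ge0$ that depend on finitely many Fourier modes. The claim follows by density and duality.
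\end{proof}

For a solution with a force, define
\[
\sfb(t)=\log\Big\|\frac{d\Law(\bu(t))}{d\rho}\Big\|_{L^{3/2}(\rho)}\in[0,\infty].
\]

\begin{proposition}\label{prop:apriori}
There are $c,C_0>0$ such that every solution with a force $|f|\le M$ satisfies, for all $t\in T_*\Z_{\ge0}$,
\begin{gather}
\sfb(t)\le2^{-t/T_*}\sfb(0)+C_0(1+M^2),\label{relax}\\
\log\E\exp\Big(\sup_{[t,t+T_*]}R(u)^c\Big)\le\sfb(0)+C_0(1+M^2).\label{tail}
\end{gather}
In particular, $\sup_{t\ge0}\E R(u(t))^q\le C_q(1+M^2+\sfb(0))^{q/c}$ for every $q\ge1$.
\end{proposition}

\begin{proof}
For $\ph\ge0$, \eqref{girsanov}, H\"older's inequality and Proposition \ref{prop:hyper} give
\[
\E\ph(\bu(T_*))\le e^{CM^2+\sfb(0)/2}\|P_{T_*}(\ph^2)\|_{L^3(\rho)}^{1/2}\le Ce^{CM^2+\sfb(0)/2}\|\ph\|_{L^3(\rho)}.
\]
So $\sfb(T_*)\le\frac12\sfb(0)+C(1+M^2)$. Restarting at the multiples of $T_*$ gives \eqref{relax}.

Let $R_*=\sup_{[0,T_*]}R(u)$. When there is no force, \eqref{duhamel} and \eqref{binom} give
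\[
R_*\les\sup_{[0,T_*]}R(z)\,\Big(1+\int_0^{T_*}R(u(t))\,dt\Big)^m.
\]
By the invariance of $\rho$ and Lemma \ref{lem:gauss}, we get $(\E_\rho R_*^q)^{1/q}\le Cq^C$. Hence $\E_\rho\exp(6R_*^c)<\infty$ for small $c$. In the general case, \eqref{girsanov} and H\"older's inequality give
\[
\E\exp(R_*^c)\le e^{CM^2+\sfb(0)/2}\big(\E_\rho\exp(6R_*^c)\big)^{1/6}.
\]
Restarting at time $t$ and using \eqref{relax} gives \eqref{tail}, after enlarging $C_0$.
\end{proof}

Our iteration propagates bounds on time averages that are stable under small adapted changes of the force.

\begin{definition}
Let $f$ be a deterministic force and let $\delta\in(0,1]$. Let $\cS(f,\delta,B)$ be the class of all solutions, on any filtered probability space, that have $\sfb(0)\le B$ and a force $f+h$ with $|h|\le\delta$. For a measurable function $\Psi(t,\bu)\ge0$, set
\[
[\Psi]_{f,\delta}=\sup_{B<\infty}\ \limsup_{t\to\infty}\ \sup_{u\in\cS(f,\delta,B)}\ \frac1t\int_0^t\E\Psi(t',\bu(t'))\,dt'.
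\]
\end{definition}

We apply this to bounded Lipschitz functions on $\cH^{-\eps}$, and to the powers of
\[
\Psi_F(t,\bu)=\|\wick{p(u)}+F(t)\|_{\cC^{-\kappa}},
\]
where $F$ is smooth and periodic in time. By \eqref{relax}, the dependence on $B$ disappears after a finite time. So Proposition \ref{prop:apriori} gives $[\Psi_F^q]_{f,\delta}<\infty$ for every $q$.

\begin{lemma}\label{lem:base}
Let $f\in C^\infty(\T^2)$, and let $\ph\ge0$ be bounded and Borel. Then $\lim_{\delta\to0}[\ph]_{f,\delta}\le\int\ph\,d\rho_f$.
\end{lemma}

\begin{proof}
Let $T\in T_*\N$. Let $\ph_T(\bu_0)$ be the expected average of $\ph$ over $[0,T]$ for the equation with force $f$ and datum $\bu_0$. By the mean ergodic theorem, $\ph_T\to\int\ph\,d\rho_f$ in $\rho_f$-measure. Since $\ph$ is bounded, the convergence also holds in $L^3(\rho)$.

Let $u\in\cS(f,\delta,B)$, and let $t\in T\N$ be large, depending on $B$. By \eqref{relax}, $\sfb(t)$ is bounded by a constant that depends only on $f$. By Girsanov's theorem and Pinsker's inequality, removing $h$ on $[t,t+T]$ changes the law of the path by at most $C\delta\sqrt T$ in total variation. Therefore
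\[
\frac1T\int_t^{t+T}\E\ph(\bu(t'))\,dt'\le\int\ph\,d\rho_f+C\Big\|\ph_T-\int\ph\,d\rho_f\Big\|_{L^3(\rho)}+C\delta\sqrt T.
\]
The right-hand side bounds $[\ph]_{f,\delta}$. Let $\delta\to0$, and then $T\to\infty$.
\end{proof}

\subsection{Replacing the force}
In this subsection, we fix a smooth function $f$ on $\R\times\T^2$ with time period $\ell\in T_*\N$. We also fix a smooth $1$-periodic function $\beta\ge0$ with mean one. It concentrates the action of the waves into short pulses, which is needed only for the second bound in \eqref{mom1}. The parameter $T\in\ell\N$ is large. Constants may depend on everything that is fixed, but not on $T$.

\begin{lemma}\label{lem:step}
There are smooth functions $w,g,f'$ on $\R\times\T^2$, with time period $\ell'=T^2+T\lceil e^{T^2}\rceil$, that have the following properties.
\begin{enumerate}
\item On a neighbourhood of the time interval $[0,T^2]$, we have $w=g=0$ and $f'=f$.
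\item $|g(t,x)|\le\beta(nt)|f(t,x)|$, where $n=\lceil e^T\rceil$.
\item $|f'|\le e^{CT}$, and the set $\{t:f'\not\equiv0\text{ on }[t,t+1]\times\T^2\}$ has density at most $C/T$.
\item Set $\cE=f'-f-Lw+g$. For all $t$, all $N\le\infty$ and all $1\le j<m$,
\[
\|\cE\|_{\cA^{-\sigma}}+\|aw^m+g\|_{\cA^{-\sigma}}+\|(\pi_Nw)^j\|_{\cA^{-\sigma}}+\|\partial_tw\|_{\cA^{-1-\sigma}}\le Ce^{-T}.
\]
At the times when $g(t)=0$, this also holds for $j=m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first work on $[0,T]$. Take $\chi\in C_c^\infty((2,T-2))$ equal to $1$ on $[3,T-3]$, and $\tilde\chi\in C_c^\infty((0,T))$ equal to $1$ on $[1,T-1]$. We choose both with values in $[0,1]$ and with derivatives bounded uniformly in $T$. Set $g=\beta(nt)\chi f$, so that $\|g\|_{C^7}\le Ce^{7T}$. Let $w_*$ be given by Proposition \ref{prop:wave} with $F=-g/a$ and $\Lambda=e^{8T}$. Let $\beta_2$ be a $1$-periodic function with $\beta_2''=\beta-1$, and define
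\[
w=\tilde\chi w_*+w_c,\qquad w_c=n^{-2}\beta_2(nt)\chi f,\qquad f'=(1-\chi)f+[L,\tilde\chi]w_*.
\]
In $\cA^1$, we have $w_c=O(n^{-2})$, $\partial_tw_c=O(n^{-1})$, and $Lw_c=g-\chi f+O(n^{-1})$. Hence $\cE=-\tilde\chi Lw_*+O(n^{-1})$. Also, $a(\tilde\chi w_*)^m+g=\tilde\chi^m(aw_*^m+g)$. In the binomial expansion of $(\pi_Nw)^j$, $j\le m$, each term that contains $\pi_Nw_c$ is $O(n^{-2})$ in $\cA^{-\sigma}$, by \eqref{peetre}. This proves (iv) on $[0,T]$. Moreover, $|f'|\le e^{CT}$, $f'$ vanishes on $[3,T-3]$, and near the endpoints we have $w=g=0$ and $f'=f$.

On $[0,T^2]$, we now set $w=g=0$ and $f'=f$. On $[T^2,\ell']$, we place $\lceil e^{T^2}\rceil$ consecutive translates of the functions just built. Finally, we extend periodically. All translations are by multiples of $\ell$, so (i)--(iv) hold.
\end{proof}

The interval $[0,T^2]$ is the recovery phase, and $[T^2,\ell']$ is the shadowing phase.

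\begin{proposition}\label{prop:shadow}
Let $0<\delta'<\delta\le1$ and $q\ge1$. Let $\ph\ge0$ be bounded and Lipschitz on $\cH^{-\eps}$, and let $F$ be smooth with time period $\ell$. Then
\[
\limsup_{T\to\infty}\,[\ph]_{f',\delta'}\le[\ph]_{f,\delta},\qquad\limsup_{T\to\infty}\,[\Psi_{F+g}^q]_{f',\delta'}\le[\Psi_F^q]_{f,\delta}.
\]
\end{proposition}

\begin{proof}
Let $u\in\cS(f',\delta',B)$ have the force $f'+h$.

\smallskip\noindent\emph{Step 1: recovery.}
By \eqref{relax} and Lemma \ref{lem:step}(iii), we have $\sfb(i\ell')\le e^{CT}$ for all integers $i\ge i_0(B)$. By periodicity, it suffices to estimate the averages over $[0,\ell']$ under the assumption $\sfb(0)\le e^{CT}$. All the estimates below are uniform over such solutions. Proposition \ref{prop:apriori} gives the rough bound
\begin{equation}\label{rough}
\sup_t\E\Psi_{F+g}(t,\bu(t))^{2q}\le e^{CT}.
\end{equation}
Let $t_0=T^2$. The interval $[0,t_0]$ contributes at most $T^2e^{CT}/\ell'=o(1)$ to either average. On this interval the force is $f+h$, which is bounded independently of $T$. So \eqref{relax} gives
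\[
\sfb(t_0)\le2^{-T^2/T_*}e^{CT}+C\le B_0,
\]
with $B_0$ independent of $T$.

\smallskip\noindent\emph{Step 2: the feedback shift.}
Let $\Pi$ be a smooth Littlewood--Paley projection onto frequencies $\les e^{T/2}$. Since $\kappa\le1/8$,
\begin{equation}\label{LP}
\|(1-\Pi)Q\|_{\cC^{-1/4}}\les e^{-T/16}\|Q\|_{\cC^{-\kappa}},\qquad\|\Pi Q\|_{L^\infty}\les e^{T/16}\|Q\|_{\cC^{-\kappa}}.
\end{equation}
Let $r$ be the maximal $\cC^{1/4}$-valued solution, with zero data at $t_0$, of
\[
Lr=\cE-(1-\Pi)Q,\qquad Q:=\wick{p(u)}+g-\wick{p(y)},\qquad y:=u-w-r.
\]
This equation is locally Lipschitz in $r$, and its solution is adapted. By the definition of $\cE$,
\begin{equation}\label{yeq}
Ly+\wick{p(y)}=f+h-\Pi Q+\sqrt2\,\xi,\qquad(y,\partial_ty)(t_0)=\bu(t_0).
\end{equation}
Define the stopping time
\[
\tau=\ell'\wedge\inf\big\{t\ge t_0:\ R(y(t))\ge e^{T/20}\ \text{ or }\ \|r(t)\|_{\cC^{1/4}}\ge1\big\}.
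\]
Expanding in powers of $w$, we find
\[
Q=\big(\wick{p(y+r)}-\wick{p(y)}\big)+\sum_{j=1}^{m-1}\frac{w^j}{j!}\,\wick{p^{(j)}(y+r)}+(aw^m+g).
\]
By \eqref{prod}, \eqref{binom} and Lemma \ref{lem:step}(iv), we have on $[t_0,\tau)$
\[
\|Q\|_{\cC^{-\kappa}}\le Ce^{T/20}\big(\|r\|_{\cC^{1/4}}+e^{-T}\big).
\]
Let $r_*=\sup_{[t_0,\tau]}\|r\|_{\cC^{1/4}}$. By \eqref{duhamel} and \eqref{LP}, $r_*\le Ce^{-T}+Ce^{-T/80}(r_*+e^{-T})$. So $r_*\le Ce^{-T}$ for large $T$, and the second condition in the definition of $\tau$ is never met. Using \eqref{duhamel}, \eqref{LP} and Lemma \ref{lem:step}(iv) again, we obtain
\begin{equation}\label{close}
\|Q\|_{\cC^{-\kappa}}+\|\Pi Q\|_{L^\infty}+\|\bu-(y,\partial_ty)\|_{\cH^{-\eps}}\le e^{-T/2}\qquad\text{on }[t_0,\tau).
\end{equation}

\smallskip\noindent\emph{Step 3: the stopping time is rarely reached.}
Let $\bar u$ be the global solution on $[t_0,\infty)$ with datum $\bu(t_0)$ and force $f+h-\mathbf 1_{\{t<\tau\}}\Pi Q$. For large $T$ we have $e^{-T/2}\le\delta-\delta'$, so $\bar u(t_0+\cdot)\in\cS(f,\delta,B_0)$. By \eqref{yeq} and uniqueness, $\bar u=y$ on $[t_0,\tau]$. Therefore \eqref{tail} gives
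\[
\PP(\tau<\ell')\le\PP\Big(\sup_{[t_0,\ell']}R(\bar u)\ge e^{T/20}\Big)\le C\ell'\exp\big(-e^{cT/20}\big).
\]
By \eqref{rough} and Cauchy--Schwarz, the event $\{\tau<\ell'\}$ contributes $o(1)$ to either average. On its complement, \eqref{close} gives, for $t_0\le t<\ell'$,
\[
\ph(\bu(t))\le\ph(\bar\bu(t))+Ce^{-T/2},\qquad\Psi_{F+g}(t,\bu(t))\le\Psi_F(t,\bar\bu(t))+e^{-T/2}.
\]
Finally, $t_0\in\ell\N$, $\ell'-t_0\to\infty$, and $B_0$ does not depend on $T$. So the averages of $\E\ph(\bar\bu)$ and $\E\Psi_F^q(t,\bar\bu)$ over $[t_0,\ell']$ are at most $[\ph]_{f,\delta}+o(1)$ and $[\Psi_F^q]_{f,\delta}+o(1)$ respectively.
\end{proof}

\subsection{Non-uniqueness of the invariant measure}
After passing to the least concave majorant and subtracting a constant, we may assume that $\phi$ is concave, with $\phi(0)=0$. Then $\phi$ and $\tilde\phi(x):=\phi(\log(1+x))$ are subadditive. The main work is in the following statement.

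\begin{proposition}\label{prop:limit}
Let $f\in C^\infty(\T^2)$ and $\eta>0$. Let $\ph_1,\dots,\ph_d\ge0$ be bounded and Lipschitz on $\cH^{-\eps}$. Then there is $\mu\in\cM_\phi$ with $\int\ph_i\,d\mu\le\int\ph_i\,d\rho_f+3\eta$ for all $i$.
\end{proposition}

\begin{proof}
\emph{Step 1: the iteration.}
Set $f_0=f$, $\ell_0=T_*$ and $W_0=F_0=0$. By Lemma \ref{lem:base}, there is $\delta_0\in(0,1]$ with $[\ph_i]_{f_0,\delta_0}\le\int\ph_i\,d\rho_f+\eta$ for all $i$. Let $\delta_k=2^{-k}\delta_0$, and abbreviate $[\,\cdot\,]_k=[\,\cdot\,]_{f_k,\delta_k}$. We write $\|\cdot\|_\infty$ for the supremum in space and time.

At stage $k\ge1$, first choose the profile $\beta_k$ so that
\begin{equation}\label{pulse}
\int_0^1\phi\big(\|f_{k-1}\|_\infty\,\beta_k(t)\big)\,dt\le2^{-k}.
\end{equation}
This is possible. Indeed, if $\beta_k$ is supported on a fraction $\alpha$ of its period, Jensen's inequality bounds the integral by $\alpha\,\phi(\|f_{k-1}\|_\infty/\alpha)$, which tends to $0$ with $\alpha$.

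Then apply Lemma \ref{lem:step} to $f_{k-1}$ and $\beta_k$. Call the resulting objects $w_k,g_k,f_k,\cE_k,n_k,\ell_k$, and set
\[
W_k=W_{k-1}+w_k,\qquad F_k=F_{k-1}+g_k.
\]
Let $d_k$ be the density in Lemma \ref{lem:step}(iii). We take $T=T_k$ so large that the following hold.
\begin{itemize}
\item[(a)] The bound in Lemma \ref{lem:step}(iv) is at most $2^{-k}(1+\sup_t\|W_{k-1}(t)\|_{\cA^\sigma})^{-m}$.
\item[(b)] $d_k\big(1+\tilde\phi(\|f_k\|_\infty)\big)\le2^{-k}$.
\item[(c)] $[\ph_i]_k\le[\ph_i]_{k-1}+2^{-k}\eta$ for all $i$, and $[\Psi_{F_k}^q]_k\le[\Psi_{F_{k-1}}^q]_{k-1}+2^{-k}$ for $q=1,\dots,k$.
\end{itemize}
Condition (b) can be met because its left-hand side is at most $C(1+\phi(CT))/T=o(1)$. Condition (c) can be met by Proposition \ref{prop:shadow}. It implies that
\begin{equation}\label{unif}
\sup_k\,[\ph_i]_k\le\int\ph_i\,d\rho_f+2\eta,\qquad C_q:=\sup_k\,[\Psi_{F_k}^q]_k<\infty\quad(q\in\N).
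\end{equation}

\smallskip\noindent\emph{Step 2: the limit of the waves.}
Since $\ell_k$ divides $\ell_{k+1}$, there is a random sequence $(s_k)$ with $s_k$ uniform on $[0,\ell_k)$ and $s_{k+1}\equiv s_k$ modulo $\ell_k$. A tilde will denote the corresponding time shift, as in $\tilde W_k=W_k(s_k+\cdot)$. Note that $\tilde W_k=\tilde W_{k-1}+\tilde w_k$.

The probability that $\tilde f_k$ is not identically zero on a given unit interval is $d_k\le2^{-k}$. By the Borel--Cantelli lemma and Lemma \ref{lem:step}(ii), almost surely
\begin{equation}\label{locfin}
\text{on each bounded time interval, }\tilde f_k=\tilde g_k=0\text{ for all large }k.
\end{equation}
In particular, $\tilde F_k$ converges to the locally finite sum $F=\sum_k\tilde g_k$. By (a), \eqref{peetre} and the binomial formula,
\[
\|(\pi_N\tilde W_k)^j-(\pi_N\tilde W_{k-1})^j\|_{\cA^{-\sigma}}\le2^{m-k}\qquad(N\le\infty).
\]
For $j<m$ this holds at all times, and for $j=m$ it holds whenever $\tilde g_k=0$. Hence the limits $W^{[j]}=\lim_k\tilde W_k^j$ exist in $C(\R_+;\cA^{-\sigma})$ for $j\le m$. Here and below, convergence in time is locally uniform. For $j<m$, the norm of $W^{[j]}$ is bounded by a deterministic constant.

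Write $W=W^{[1]}$. The last estimate is uniform in $N$, so we can exchange the limits in $k$ and $N$. This gives
\begin{equation}\label{Wpowers}
(\pi_NW)^j\to W^{[j]}\quad\text{in }C(\R_+;\cA^{-\sigma}),\qquad j\le m.
\end{equation}
By (a), we also have $\tilde\bW_k\to\bW$ in $C(\R_+;\cH^{-\eps})$.

Lemma \ref{lem:step}(ii) gives
\begin{align*}
\|F(0)\|_{L^\infty}&\le\sum_{k\ge1}\|f_{k-1}\|_\infty\,\beta_k(n_ks_k)\,\mathbf 1_{\{\tilde g_k(0)\ne0\}},\\
\int_0^1\|F(t)\|_{L^\infty}dt&\le\sum_{k\ge0}\|f_k\|_\infty\,\mathbf 1_{\{\tilde f_k\not\equiv0\text{ on }[0,1]\}}.
\end{align*}
The variable $n_ks_k$ is uniform modulo $1$. By subadditivity, \eqref{pulse} and (b), we conclude that
\begin{equation}\label{Fmom}
\E\phi\big(\|F(0)\|_{L^\infty}\big)+\E\tilde\phi\Big(\int_0^1\|F(t)\|_{L^\infty}dt\Big)<\infty.
\end{equation}

\smallskip\noindent\emph{Step 3: tightness.}
Let $u_k$ be the solution with force $f_k$ and initial law $\rho$. We use the same datum and noise for all $k$, independent of $(s_k)$, and we denote the linear solution by $\bz$. By \eqref{unif}, we can choose $\Lambda_k\in\ell_k\N$ with $\Lambda_k\ge k$ such that, for $t\ge\Lambda_k$ and $q\le k$,
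\begin{equation}\label{avg}
\frac1t\int_0^t\E\ph_i(\bu_k)\,dt'\le\int\ph_i\,d\rho_f+3\eta,\qquad\frac1t\int_0^t\E\|\wick{p(u_k)}+F_k\|_{\cC^{-\kappa}}^q\,dt'\le C_q+1.
\end{equation}
Adding to $s_k$ an independent random multiple of $\ell_k$, we obtain a time $t_k$ that is uniform on $[0,\Lambda_k)$ and independent of $u_k$.

Set $v_k=u_k-z-W_k$. The function $W_k$ vanishes near $t=0$. Summing the definitions of $\cE_1,\dots,\cE_k$, we get
\[
v_k=\cI G_k,\qquad G_k=f_0+\sum_{i\le k}\cE_i-\big(\wick{p(u_k)}+F_k\big).
\]
Fix $T$ and $q\ge2$. By (a), \eqref{avg}, \eqref{duhamel} and Young's convolution inequality,
\begin{equation}\label{vk}
\limsup_{k\to\infty}\E\Big[\sup_{[t_k,t_k+T]}\big(\|v_k\|_{\cC^{3/8}}+\|\bv_k\|_{\cH^{1-2\kappa}}\big)^q+\int_{t_k}^{t_k+T}\|G_k\|_{\cC^{-\kappa}}^q\,dt\Big]<\infty.
\end{equation}
The equation $Lv_k=G_k$ then bounds $\partial_t\bv_k(t_k+\cdot)$ in $L^2(\Omega\times[0,T];\cH^{-2\kappa})$. By compact embeddings and the Arzel\`a--Ascoli theorem, $\bv_k(t_k+\cdot)$ is tight in $C(\R_+;\cC^{1/4}\times H^{-\eps})$.

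Next, consider the law of $(\bz,(\wick{z^j})_{j\le m})(t_k+\cdot)$ on $C(\R_+;\cH^{-\eps}\times\cX^m)$. It has a density with respect to the law of the stationary Gaussian object of Lemma \ref{lem:gauss}, and the $L^2$ norm of this density is at most $\|d\rho/d\bg\|_{L^2(\bg)}$. So these laws are tight, and every limit point has a density with the same bound. In particular, under a limit point, the last $m$ components are the Wick powers of $z$, the limits that define them exist in $C(\R_+;\cX)$, and they have all moments.

We pass to a subsequence and use Skorokhod's representation. We may then assume that
\[
\big(\bz,\ (\wick{z^j})_j,\ \bv_k,\ \bW_k,\ (W_k^j)_j,\ F_k\big)(t_k+\cdot)
\]
converges almost surely. We denote the limit by $(\bz,(\wick{z^j})_j,\bv,\bW,(W^{[j]})_j,F)$. Its last three entries have the law described in Step 2. Set
\[
\bu=\bz+\bW+\bv,\qquad\mu=\Law(\bu(0)).
\]
By \eqref{avg}, $\int\ph_i\,d\mu\le\int\ph_i\,d\rho_f+3\eta$. The laws of $t_k$ and $t_k+t$ differ by $O(t/\Lambda_k)$ in total variation. Hence $\Law(\bu(t))=\mu$ for every $t\ge0$.

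\smallskip\noindent\emph{Step 4: the limit is the Markov process.}
For $j\le m$, we have
\[
H_j(\pi_Nu;c_N)=\sum_{i=0}^j\binom ji(\pi_NW)^i\,H_{j-i}(\pi_N(z+v);c_N).
\]
By \eqref{Wpowers}, \eqref{binom} and \eqref{prod}, this converges in $C(\R_+;\cC^{-\kappa})$. So the Wick powers of $u$ exist, and
\begin{equation}\label{wicku}
\wick{u^j}=\sum_{i=0}^j\binom jiW^{[i]}\,\wick{(z+v)^{j-i}}.
\end{equation}
The same formula holds for $u_k$, with $W_k^i$ and $v_k$ in place of $W^{[i]}$ and $v$. By \eqref{prod} again, $\wick{p(u_k)}(t_k+\cdot)\to\wick{p(u)}$ in $C(\R_+;\cC^{-\kappa})$.

We now pass to the limit in the Duhamel formula for $\bu_k$ started at $t_k$. The force disappears by \eqref{locfin}, and we obtain
\[
\bu(t)=S(t)\bu(0)+\bpsi(t)-\int_0^tS(t-t')\big(0,\wick{p(u(t'))}\big)\,dt',\qquad\bpsi(t):=\bz(t)-S(t)\bz(0).
\]
The process $\bpsi$ is the stochastic convolution of a white noise and is independent of $\bu(0)$, because this is true for each $k$.

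The linear solution with datum $\bu(0)$ has first component $u+\cI(\wick{p(u)})$. By \eqref{duhamel}, the second term is continuous in $\cC^{1/4}$, and together with its time derivative it is continuous in $\cH^{1-\eps}$. By \eqref{binom}, the Wick powers of the linear solution therefore exist in $C(\R_+;\cC^{-\kappa})\subset C(\R_+;W^{-\eps,\infty})$. Independence and Fubini's theorem give $\mu(\Gamma)=1$. By uniqueness in the local theory, $\bu$ is the Markov process with initial law $\mu$. Hence $\mu$ is invariant.

\smallskip\noindent\emph{Step 5: moments.}
By \eqref{vk} and Fatou's lemma, $\|v(0)\|_{\cC^{1/4}}$ has all moments. For $j<m$, formula \eqref{wicku} only involves the bounded terms $W^{[i]}$, $i<m$. This gives \eqref{mom2}. By \eqref{avg} and Fatou's lemma,
\[
\E\|\wick{p(u(0))}+F(0)\|_{\cC^{-\kappa}}+\E\int_0^1\|\wick{p(u)}+F\|_{\cC^{-\kappa}}\,dt<\infty.
\]
Together with \eqref{Fmom} and subadditivity, this gives \eqref{mom1}.
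\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:limit} to finite families that contain $\|\ph\|_\infty-\ph$ together with each $\ph$. It follows that every $\rho_f$ lies in the weak closure of $\cM_\phi$. By Lemma \ref{lem:dense}, so does $\delta_{y_0}\otimes\gw$ for every smooth $y_0$. The set $\cM_\phi$ is convex, and convex combinations of the $\delta_{y_0}$ are dense among probability measures on $H^{-\eps}$. This proves the first statement.

Let $G(\bu)=\hat u(n_0)/(1+|\hat u(n_0)|)$, where $n_0=(1,0)$. By the first statement, some $\mu\in\cM_\phi$ has $\int G\,d\mu\ne0$. Consider its ergodic decomposition \cite{Dy}. Almost every component satisfies the countably many conditions \eqref{mom1} and \eqref{mom2}. So there is an ergodic $\mu'\in\cM_\phi$ with $\int G\,d\mu'\ne0$. The equation commutes with translations, so the translates of $\mu'$ by $(\theta,0)$, $\theta\in[0,2\pi)$, are ergodic elements of $\cM_\phi$. They are distinct, because such a translation multiplies $\int G\,d\mu'$ by $e^{-i\theta}$.
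\end{proof}

\subsection{Uniqueness under a logarithmic moment}
We use two known results. The first is due to Tanny and O'Brien \cite{Ta,OB}. If $(X_n)_{n\in\Z}$ is a stationary sequence of finite nonnegative random variables, then almost surely
\begin{equation}\label{tanny}
\limsup_{n\to\infty}\frac{X_n}n=\limsup_{n\to\infty}\frac{X_{-n}}n\in\{0,\infty\}.
\end{equation}
The general case reduces to the ergodic one by conditioning on the invariant $\sigma$-algebra.

The second is Tolomeo's coupling estimate \cite[Lemma 3.7 and Proposition 3.8]{T}. For $\rho$-almost every $\bz$ and every $\bv\in\cH^{1-\eps}$, there are $\theta=\theta(\bz,\bv)<1$ and $C=C(\bz,\bv)$ such that
\begin{equation}\label{coupling}
|P_t\ph(\bz+\bv)-P_t\ph(\bz)|\le2\theta+Ce^{-t/4}(1+\Lip\ph)
\end{equation}
for all $t\ge0$ and all Lipschitz $\ph:\cH^{-\eps}\to[-1,1]$.

\begin{proof}[Proof of Theorem \ref{thm:unique}]
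Since $\E_\rho\cN_1<\infty$, (i) implies (ii). The sequence $X_n=\log(1+\cN_n-\cN_{n-1})$ is stationary. Under (ii), the Borel--Cantelli lemma gives $X_n/n\to0$, and (iii) follows.

Assume (iii). The absolutely continuous and singular parts of $\mu$ with respect to $\rho$ are both invariant. The first is a multiple of $\rho$, by ergodicity. The second, if it is nonzero, still satisfies (iii) after normalisation. So it suffices to derive a contradiction when $\mu\perp\rho$.

By Duhamel's formula,
\[
\bu(n)=S(1)\bu(n-1)+\bpsi_n+\mathbf G_n,\qquad\|\mathbf G_n\|_{\cH^{1-\eps}}\les e^{X_n},
\]
where the $\bpsi_n$ are independent copies of $\bpsi(1)$. Extend the stationary sequence $(\bu(n),\bpsi_n,\mathbf G_n,X_n)$ to $n\in\Z$. By (iii) and \eqref{tanny}, $X_{-n}/n\to0$ almost surely. We have
\[
\bu(0)=S(n)\bu(-n)+\sum_{j=0}^{n-1}S(j)\bpsi_{-j}+\sum_{j=0}^{n-1}S(j)\mathbf G_{-j}.
\]
As $n\to\infty$, the first term tends to $0$ in probability. The second converges to a random variable $\mathbf Z$ with law $\bg$, which is equivalent to $\rho$. The third converges absolutely in $\cH^{1-\eps}$. Thus $\bu(0)-\mathbf Z\in\cH^{1-\eps}$ almost surely.

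We finish as in the proof of the support theorem of \cite{T}. Since $\mu\perp\rho$, there are Lipschitz functions $\ph_n:\cH^{-\eps}\to[-1,1]$ with
\[
\int(1-\ph_n)\,d\mu+\int(1+\ph_n)\,d\rho\le2^{-n}.
\]
Choose times $t_n$ with $e^{-t_n/4}(1+\Lip\ph_n)\to0$. By invariance, $P_{t_n}\ph_n\to1$ $\mu$-almost everywhere, and $P_{t_n}\ph_n\to-1$ $\rho$-almost everywhere. Hence $P_{t_n}\ph_n(\bu(0))-P_{t_n}\ph_n(\mathbf Z)\to2$ almost surely. This contradicts \eqref{coupling}.
\end{proof}

\end{document}
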